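\documentclass[a4paper]{amsproc}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\newcommand{\bX}{\mathbb X}
\newcommand{\Gh}{\widehat{\mathbb G}_m}
\newcommand{\Gt}{\widetilde{\mathbb G}_m}
\newcommand{\cO}{\mathscr O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
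\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\HO}{HO}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\qlog}{qlog}

\title{Hecke orbits on Siegel threefolds and $p$-adic nowhere density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $Z$ be a closed subvariety of dimension at most two of a Siegel threefold over $\mathbb C_p$. We show that the union of all Hecke translates of $Z$, including those at $p$, is nowhere dense for the $p$-adic topology. This proves the $p$-adic nowhere density conjecture for $\mathrm{GSp}_4$, for every prime and every level, with no condition on the reduction. We deduce that the principally polarized abelian surfaces isogenous to a member of a given two-dimensional family are nowhere dense.
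\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $C=\mathbb C_p$, and let $\mathrm{Sh}$ be a Shimura variety of finite level over $C$. The \emph{Hecke orbit} $\HO(Z)\subset\mathrm{Sh}(C)$ of a closed subvariety $Z$ is the union of its images under all finite adelic Hecke correspondences. On the moduli space $\cA_g$ of principally polarized abelian varieties, a point lies in $\HO(Z)$ if it is related to a point of $Z$ by an isogeny respecting the polarizations up to a scalar. We give $\mathrm{Sh}(C)$ the $p$-adic topology.

\subsection{The conjecture and the known cases}
Over the complex numbers the Hecke orbit of a single point is dense. The opposite is expected over $C$. The following folklore conjecture was formulated by Fu \cite[Conj.~1.3]{Fu1}; see also \cite[\S1]{Fu3}.

\begin{conj}
If $\mathrm{Sh}$ is of Hodge type and $\dim Z<\dim\mathrm{Sh}$, then $\HO(Z)$ is nowhere dense in $\mathrm{Sh}(C)$.
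\end{conj}

In the presence of good reduction, the theorem of Maulik and Poonen \cite{MP} gives such statements for points and for subvarieties with extra endomorphisms. For arbitrary $Z$, Fu \cite{Fu3} proved the conjecture for projective unitary Shimura varieties that are globally uniformized by products of Drinfeld spaces. There $Z$ is covered by finitely many affinoids of the uniformizing space. Some finiteness is needed, since an open analytic disc in a Drinfeld space can have a dense orbit \cite{Fu2}.

\subsection{The Siegel threefold}
Our main result is the conjecture for $\mathrm{GSp}_4$.

\begin{mainthm}\label{A}
Let $p$ be any prime and let $\mathrm{Sh}$ be a Siegel threefold of any level over $C$. If $Z\subset\mathrm{Sh}$ is a closed subvariety with $\dim Z\le2$, then $\HO(Z)$ is nowhere dense in $\mathrm{Sh}(C)$.
\end{mainthm}

The subvariety $Z$ need not be defined over $\overline\Q_p$. The polarizations can be removed from the statement.

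\begin{maincor}\label{B}
Consider an abelian scheme of relative dimension two over a variety of dimension at most two over $C$. The points of $\cA_2(C)$ whose abelian surface is isogenous to one of its fibers form a nowhere dense set.
\end{maincor}

We do not prove the conjecture for $\cA_g$ with $g\ge3$.

The compactness argument of \cite{Fu3} is not available here. A Siegel threefold has infinitely many residue discs of several types. Hecke operators at $p$ can push a point towards the boundary of its disc in some directions, at different speeds, while contracting other directions towards torsion sections.

We therefore argue with sequences. If $\HO(Z)$ is somewhere dense, there are points $z_n\in Z$ isogenous to points $x_n$ that approach a generic point. The sequence $(z_n)$ defines a valuation of higher rank. At each scale of this valuation, a Frobenius twist of the coordinates of $z_n$ has a limit, which we express through the periods of $\lim x_n$. We then show that these limits are too independent to satisfy the equation of $Z$. The hardest case is that of $p$-rank one, where the deformation space comes from a biextension and two transcendence properties of the Mazur--Tate splitting are required.

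Several ingredients go back to earlier work. Reducing a family of power series to finitely many dominant coefficients is a device of Denef and van den Dries \cite{DD}. The ordinary case is close in spirit to \cite{TV,Serban}. The comparison of two rates of convergence in Case~2 of \S\ref{s.cases} is modelled on Chai's rigidity argument \cite{Chai}, and Lemma~\ref{l.u} on the tilting of the anticanonical tower \cite{Sch}. For bad reduction we separate a degenerating object into a classical part and a monodromy, as Raynaud \cite{Ray} does for $1$-motives and Kato does for log $p$-divisible groups (see \cite[\S3.2]{BWZ}).

Section~\ref{s.general} contains the valuation theory. In Section~\ref{s.local} we produce a local equation and choose the generic point. Sections~\ref{s.ord}, \ref{s.one} and~\ref{s.ss} treat the ordinary, the $p$-rank one and the supersingular case. Theorem~\ref{A} and Corollary~\ref{B} are deduced in Section~\ref{s.end}.

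\section{General results}\label{s.general}

Put $k=\overline\F_p$, $W=W(k)$ and $K=W[1/p]$. The letter $L$ denotes a finite extension of $K$ in $C$. We normalize $\val(p)=1$ and fix a homomorphism $\Q\to C^\times$, $\lambda\mapsto p^\lambda$. It gives elements $\varpi^\lambda$ of the tilt $C^\flat$ with $(\varpi^\lambda)^\sharp=p^\lambda$.

\subsection{Scales}
Fix a nonprincipal ultrafilter on $\mathbb N$, to which ``almost all $n$'' refers. We write $X^*$ for the ultrapower of a set $X$. The field $C^*$ has value group $\Q^*$, maximal ideal $\fm^*$ and residue field $k^*$. An element of $\Q^*$ is \emph{finite} if its absolute value is bounded by an integer. It then has a standard part in $\mathbb R$, and it is \emph{infinitesimal} if this is zero.

Let $\Omega$ be the ring of elements of $C^*$ whose valuation is bounded below by an integer, modulo those of positive infinite valuation. It is a complete algebraically closed extension of $C$. The same construction for $C^\flat$ gives its tilt $\Omega^\flat$. We write $\lim$ for the quotient maps, and also for limits along the ultrafilter in compact spaces.

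A \emph{scale} is an element $j\in4\Z^*$ which is zero or positive infinite. We write $j\sim j'$ if $j'-j$ is finite, $j\ll j'$ if it is positive infinite, and $j\lesssim j'$ in either case. Every $t\in\fm^*$ has a scale $j(t)$, unique up to $\sim$. It is $0$ if $\val(t)$ is not infinitesimal. Otherwise $p^{j(t)}\val(t)$ is finite and not infinitesimal.

Put $(C_0,\Omega_0)=(C,\Omega)$ and $\ell_0=\lim$. For $j\ne0$ put $(C_j,\Omega_j)=(C^\flat,\Omega^\flat)$ and
\[\ell_j(t)=\lim\,(t^\flat)^{p^j},\qquad\text{where }(t^\flat)^\sharp=t.\]
This does not depend on the choice of $t^\flat$. The map $\ell_j$ is a ring homomorphism on the set where $p^j\val(t)$ is bounded below by an integer, and $\val(\ell_jt)$ is the standard part of $p^j\val(t)$. For $t\in\fm^*$, the element $\ell_jt$ is a unit if $j\ll j(t)$, topologically nilpotent if $j(t)\lesssim j$, and zero if $j(t)\ll j$.

\subsection{Admissible series}
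Fix a subfield $S\subset C$ which is finitely generated over the algebraic closure $\overline K$. Fix also a perfect $k$-algebra $R$ and $k$-homomorphisms $r_n\colon R\to k$ such that $R\to k^*$ is injective. Let $K'$ be $S$ or some $L$. An \emph{admissible series} over $K'$ is an element of
\[K'\otimes_WB_h,\qquad B_h=W(R[1/h])[[T_1,\dots,T_d]],\]
for some $h\ne0$. When $K'$ is not mentioned it is $S$. Using $r_n$ for the $n$-th term, we evaluate admissible series at tuples in $\fm^*$.

\begin{lem}\label{l.finite}
Let $(F_\nu)$ be any family in $B_h^m$. After replacing $h$ by a multiple, the $B_h$-module spanned by the family is spanned by finitely many of its members.
\end{lem}
\begin{proof}
Let $B=W(\operatorname{Frac}R)[[T]]$ and let $N\subset B^m$ be the $B$-span of the family. Filter everything by the powers of $(p,T)$. The module $\gr N$ is finitely generated, and each element of $B$ is approximated to any given order by an element of some $B_h$. So, after changing $h$, the $B_h$-span of the family contains elements $G_1,\dots,G_e$ whose initial forms generate $\gr N$. By generic freeness we may assume that the quotient of $(\gr B_h)^m$ by these forms is torsion free over $R[1/h]$. The initial form of any element of $N\cap B_h^m$ is then a combination of them over $\gr B_h$. Since $B_h$ is complete, $N\cap B_h^m=\sum B_hG_i$.
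\end{proof}

Let $F=\sum F_\nu(T)T'^\nu$ be admissible and let $w$ be a tuple in $\fm^*$. We write $F(w,\cdot)\ne0$ if the specialized series in $T'$ is nonzero for almost all $n$. By the lemma, one coefficient $g=F_\nu(w)\neq0$ then has minimal valuation among all coefficients, for almost all $n$. We call $g$ a \emph{content}. If $j(t_i)\lesssim j$ for all $i$, then
\begin{equation}\label{e.limit}
\ell_j\bigl(F(w,t)/g\bigr)=\sum_\nu\ell_j\bigl(F_\nu(w)/g\bigr)\,\ell_j(t)^\nu .
\end{equation}

A \emph{monomial} is an element $p^\lambda$ with $\lambda\in\Q^*$, $\lambda>0$.

\begin{defn}
Let $J$ be a finite set of scales. A tuple $w$ in $\fm^*$ is \emph{$J$-controlled} if the following holds for every tuple $y=(p^{\lambda_i})$ of monomials. If $K'$ is $S$ or a sufficiently large $L$, and $F$ is admissible over $K'$, then $F(y,w)$ is zero or has valuation in
\begin{equation}\label{e.group}
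\Z^*+\val(K'^\times)+\sum_i\Z\lambda_i+\sum_{j\in J}p^{-j}\Q .
\end{equation}
\end{defn}

We use the following fact repeatedly. Let $L'\subset C_j$ be a complete discretely valued subfield with residue field $k$. A finite-dimensional $L'$-subspace of $C_j$ has an orthogonal basis, and the valuations of such a basis are distinct modulo $\val(L'^\times)$, since $C_j$ also has residue field $k$.

\begin{lem}\label{l.const}
Every tuple $c$ in $p\Z_p^*$, the ultrapower of $p\Z_p$, is $\emptyset$-controlled.
\end{lem}
\begin{proof}
The exponents $m$ with $m\cdot\lambda\in\Z^*+\Q$ form a finitely generated group $A$. So $A\cdot\lambda\subset N^{-1}\Z^*$ for some $N$. Let $L$ contain $p^{1/N}$ and let $F$ be admissible over $L$. Grade series by the exponent of $y$ modulo $A$ and write $F=\sum F_\chi$. By Lemma~\ref{l.finite}, every $F_\chi$ is a combination of those with $\chi$ in a finite set $I$, and the coefficients can be taken homogeneous. Hence $F=\sum_{\chi\in I}F_\chi(1+b_\chi)$ with $b_\chi\in(y)$. Each $F_\chi(y,c)$ lies in $y^mL^*$ for $m\in\chi$, so the nonzero terms have distinct valuations. This settles the case $K'=L$. For $K'=S$ write $F=\sum s_iF_i$ with $F_i$ over a large $L$ and $(s_i)$ orthogonal over $L$. Again the nonzero terms have distinct valuations.
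\end{proof}

\subsection{Independent tuples}

\begin{defn}
A tuple $\tau$ in $\fm_C$ is \emph{independent} if no nonzero element of $S\otimes_WW[[T]]$ vanishes at $\tau$. A tuple $\tau$ in $\fm_{C^\flat}$ is \emph{independent} if no nonzero element of $k[[\varpi^{1/N},T]]$ vanishes at $\tau$, for any $N$.
\end{defn}

\begin{lem}\label{l.field}
Let $w$ be $J$-controlled, let $y$ be a tuple of monomials, and let $j$ be a scale not equivalent to any element of $J$. If $j=0$, let $K'=L$ be sufficiently large and let $s_1,\dots,s_m\in S$ be linearly independent over $L$. If $j\ne0$, put $K'=S$, $m=1$ and $s_1=1$. There is a complete subfield $\cK\subset\Omega_j$, closed under unramified extensions, with the following properties.
\begin{enumerate}[(a)]
\item It contains $\ell_j(F(y,w)/G(y,w))$ whenever this is defined, for $F,G$ admissible over $K'$.
\item If $\tau$ is an independent tuple in $C_j$ and $H_1,\dots,H_m\in\cO_\cK[[T]]$ are not all zero, then $\sum s_iH_i(\tau)\ne0$.
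\end{enumerate}
\end{lem}
\begin{proof}
Multiply the group \eqref{e.group} by $p^j$, omitting the term $\val(K'^\times)$ if $j=0$. The standard parts of the finite elements form a finitely generated group $\Gamma\subset\mathbb R$, because the terms indexed by $J$ contribute nothing on their own. Choose $N$ with $\Gamma\cap\Q\subset N^{-1}\Z$. If $j=0$, take $L'=L$ with $N^{-1}\in\val(L^\times)$. If $j\ne0$, take $L'=k((\varpi^{1/N}))$ and append the monomial $y'=p^{p^{-j}/N}$ to $y$. Let $\cK$ be the completed maximal unramified extension of the closed field generated by the elements in (a). Then $L'\subset\cK$ and
\[\val(\cK^\times)\cap\Q=\val(L'^\times).\]
So a family in $C_j$ which is orthogonal over $L'$ remains orthogonal over $\cK$. For any $L'$-linear form $\phi\colon\cK\to L'$ of norm at most one, this gives $|\sum\phi(g_i)b_i|\le|\sum g_ib_i|$ for $g_i\in\cK$ and $b_i\in C_j$. A relation $\sum s_iH_i(\tau)=0$ therefore implies $\sum s_i\phi(H_i)(\tau)=0$. By the Hahn--Banach theorem we can choose $\phi$ so that some $\phi(H_i)$ is nonzero. This contradicts independence.
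\end{proof}

\begin{prop}\label{p.step}
Let $w,y,J,j$ be as in Lemma~\ref{l.field}. Let $t$ be a tuple in $\fm^*$ such that $\tau=\ell_j(t)$ is an independent tuple in $C_j$. If $F$ is admissible and $F(y,w,\cdot)\ne0$, then $F(y,w,t)\ne0$. If moreover $j\ne0$ and $g$ is a content, then $p^j\val(F(y,w,t)/g)$ is finite. The tuple $(w,t)$ is $(J\cup\{j\})$-controlled.
\end{prop}
\begin{proof}
Write $F=\sum s_iF_i$ with $s_i$ as in the lemma and $F_i$ over $K'$. Let $g$ be a content of least valuation among those of the $F_i$. By \eqref{e.limit} and the lemma, $\ell_j(F(y,w,t)/g)\ne0$. This proves the first two assertions.

The element $F(y,w,t)/g$ has the same valuation as a sufficiently long truncation of its series in $t$. Express the finitely many $s_i\tau^\nu$ that occur in an $L'$-orthogonal basis $(b_l)$. If $j\ne0$, lift $b_l$ to $\tilde b_l=(b_l^{1/p^j})^\sharp$ and lift the elements of $L'$ to Laurent series in $y'$ over $W$. If $j=0$, put $\tilde b_l=b_l$. The truncation then has the same nonzero image under $\ell_j$ as a sum $\sum g_l\tilde b_l$, where the $g_l$ are ratios of admissible series evaluated at $(y,y',w)$. So the two have the same valuation. The nonzero terms of the sum have distinct valuations, and $\val(\tilde b_l)\in p^{-j}\Q$. The last assertion follows.
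\end{proof}

Independent tuples in $C^\flat$ will come from Galois theory. Let $\cG$ be a group of continuous automorphisms of $C$ fixing $W$ and all $p^\lambda$. It fixes $k[[\varpi^{1/N}]]$, and a nonzero integral power series has finitely many zeros of a given positive valuation. Hence:
\begin{equation}\label{e.galois}
\parbox{0.85\textwidth}{if for each $i$ the stabilizer of $\tau_1,\dots,\tau_{i-1}$ in $\cG$ has an infinite orbit on $\tau_i$, then $(\tau_1,\dots,\tau_d)$ is independent.}
\end{equation}
Independent tuples in $C$ will come from tame ramification.

\begin{lem}\label{l.generic}
Let $\Sigma\subset\fm_C$ be countable and let $a_0\in\overline K$. Arbitrarily close to $a_0$ there is an element $a=a_0+\sum_mp^{\lambda_m}$ with the following property. If $H\in\cO_L[[T',T]]$, $s$ is a tuple in $\Sigma$, $a'\in L$, $\val(a-a')>M$ and $H(s,(a-a')/p^M)=0$, then $H(s,T)=0$.
\end{lem}
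\begin{proof}
There are only countably many fields $L$. Choose inductively, for large $m$, an increasing sequence $L_m$ exhausting $\overline K$ and rationals $\lambda_m\in(m,m+1)$. We require that $L_m$ contain the partial sum $a_m$ preceding $p^{\lambda_m}$, and approximations to precision $m^2$ of the first $m$ elements of $\Sigma$. We require that the denominator of $\lambda_m$ exceed $m[L_m:K]$.

Suppose that $G(T)=H(s,(T-a')/p^M)$ has a zero of finite order $e>0$ at $a$. Fix a closed disc, defined over $\overline K$, in which $a$ is the only zero. Replace $s$ by its approximation in $L_m$. For large $m$ the new series has exactly $e$ zeros in this disc, and they satisfy $\val(b-a)\ge m+1$, because $m^2$ exceeds $e(m+1)$ by an arbitrarily large amount. Such a zero $b$ has degree at most $e$ over $L_m$, while $\val(b-a_m)=\lambda_m$. This is impossible for $m>e$.
\end{proof}

\subsection{Universal covers}
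For a $p$-divisible group $G$ over $\cO_C$, let $\widetilde G=\varprojlim_pG(\cO_C)$ be the universal cover, and let $\theta(\xi)=\xi_0$ be the projection of $\xi=(\xi_m)$. Its kernel is the Tate module $T(G)$. The $\Q_p$-vector space $\widetilde G$ depends only on the isogeny class of $G$ modulo $p^\epsilon$, for any $\epsilon>0$ \cite[\S3.1]{SW}. We use the same notation over $\cO_{\Omega_j}$.

Fix a supersingular elliptic curve $E_0$ over $\F_{p^2}$ with Frobenius $\pm p$, and let $\bE$ be its formal group. Then $\widetilde\bE=\fm_{C^\flat}$, and $p^2$ acts on it as the $p^4$-th power. Similarly $\Gt=1+\fm_{C^\flat}$.

\begin{lem}\label{l.cont}
Let $G=(G_n)$ be a sequence of $p$-divisible formal groups over $\cO_C$, with isogenies $\rho\colon G\to\bE^h$ of bounded degree modulo $\pi\in\fm^*$, where $\pi\mid p$ and $j(\pi)\lesssim j$. Let $\ell_jG$ and $\ell_j\rho$ be obtained by applying $\ell_j$ to the coefficients. If the coordinates of $\theta(\xi)$ have scale $\lesssim j$, then $(\ell_j\xi_m)_m$ lies in the universal cover of $\ell_jG$, and its image under $\ell_j\rho$ is $\lim p^{j/2}\rho(\xi)$. Every element of $T(\ell_jG)$ arises in this way from $T(G)$.
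\end{lem}
\begin{proof}
Since $\rho$ has an inverse up to a fixed power of $p$, all $\xi_m$ have coordinates of scale $\lesssim j$. Lift $\rho$ to a tuple of integral power series. For even $m$, the element $\rho(\xi)\in\fm_{C^\flat}^h$ differs from $(\rho(\xi_m)^\flat)^{p^{2m}}$ by a term of valuation at least $p^{2m}\val(\pi)$. So the limits in $m$ and in $n$ commute. The last assertion holds at each finite level because $G[p^m]$ is finite flat and $C^*$ is algebraically closed. It follows in the limit by compactness.
\end{proof}

We record the multiplicative analogue. Let $\eta_n\colon\Q_p^d\to\Gt$ be linear maps converging to an injective map $\eta$, and let $v\in(\Q_p^d)^*$. For $j\ne0$, the element $\theta\eta_n(v)-1$ has scale $\lesssim j$ exactly when $p^jv$ is bounded, and then
\begin{equation}\label{e.torus}
\ell_j\bigl(\theta\eta_n(v)\bigr)=\eta(\lim p^jv).
\end{equation}

\section{Local equations}\label{s.local}

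From now on $Z\subset\cA_2$ is a proper closed subvariety over $C$. Choose a nonzero Siegel modular form $f=\sum s_if_i$ vanishing on $Z$, with $f_i$ defined over $\Z$, and let $S$ be generated over $\overline K$ by the $s_i$. Level structures prime to $p$ are added tacitly when a fine moduli space is needed.

\subsection{The classical part}
A principally polarized abelian surface over $C$ is uniformized by a polarized $1$-motive $[Y\to G]$, where $G$ is a semi-abelian scheme over $\cO_C$ with torus of rank $r\le2$ \cite[Ch.~II, III]{FC}. We have $G(C)=G(\cO_C)\times(p^\Q)^r$, functorially in $G$. This splits the $1$-motive into a principally polarized $1$-motive $M$ over $\cO_C$ and a positive definite rational form $\lambda$ of rank $r$, its monodromy. We call $H=M[p^\infty]$ the \emph{classical part}, as in \cite{BWZ}. Isogenies of abelian surfaces induce isogenies of classical parts.

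The $1$-motives $M$ are parametrized by a smooth scheme $\cY_r$ of relative dimension three over $W$, with $\cY_0=\cA_2$. For fixed $\lambda$, the map $\cY_r(\cO_C)\to\cA_2(C)$ is continuous and open. By the Serre--Tate theorem, extended to $1$-motives in \cite{BM}, a residue disc of $\cY_r$ is the deformation space $\cD$ of the polarized $p$-divisible group $\bX=H_k$. The rational Tate module $V_x$ of a point $x\in\cD(\cO_C)$ is a subspace of $\widetilde\bX$. We call $x$ and $z$ \emph{isogenous} if $V_z=\gamma V_x$ for a self-quasi-isogeny $\gamma$ of $\bX$ over $k$ respecting the polarization up to a scalar.

There are three cases.
\begin{itemize}
\item $\bX$ is ordinary. Then $\cD=\Gh^3$, with Serre--Tate coordinates $q_1,q_2,q_3$.
\item $\bX=\Q_p/\Z_p\times\bE\times\mu_{p^\infty}$ has $p$-rank one. Then $\cD$ is the completion of $\cY_1$ at the split $1$-motive with abelian part $E_0$. A point consists of a deformation $E$ of $\bE$, with parameter $u$, a point $P$ of $E$, and a point $q$ of the formal Poincar\'e biextension above $(P,P)$. A formal parameter on $E$ trivializes this $\Gh$-torsor symmetrically, so $\cD$ has coordinates $u,P,q-1$, defined over $W(\F_{p^2})$.
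\item $\bX$ is supersingular. Then $r=0$.
\end{itemize}

\begin{prop}\label{p.eq}
Suppose that the closure of $\HO(Z)$ has an interior point for which $\bX$ is not supersingular. Then there is a nonempty open set $U\subset\cD(\cO_C)$ such that for each $x_0\in U$ there exist a sequence $x_n\to x_0$, points $z_n\in\cD(\cO_C)$ isogenous to $x_n$, data $(R,r_n)$, a tuple $y$ of monomials and an admissible series $F$ with
\[F(y,\cdot)\ne0,\qquad F(y,z)=0 .\]
\end{prop}
\begin{proof}
Let $U$ be the preimage of the interior in a suitable residue disc. We can choose $x_n\to x_0$ whose abelian surfaces are Hecke translates of points of $Z$. These points have data $(M_n,\lambda_n)$, with the same $r$. Let $Y\subset\cY_{r,k}$ be the smallest closed subset containing almost all reductions of the $M_n$. It is irreducible. Over a dense affine open subset of $Y$, the $p$-divisible group is geometrically isomorphic to $\bX$. It becomes isomorphic to $\bX$ over a perfect domain $R$ integral over the coordinate ring: take a component of the perfect Igusa cover \cite[\S4.3]{CS}. Lift the reductions to points $r_n$ of $R$. The map $R\to k^*$ is injective because $R$ is an integral extension.

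The completion of $\cY_r\times W(R)$ along the tautological $R$-point maps to $\cD\times W(R)$. This map is an isomorphism, since it is so on tangent spaces at all $k$-points. Thus $M_n$ gives a point $z_n\in\cD(\cO_C)$. An isogeny of $1$-motives over $\cO_C$ is constant modulo some $p^\epsilon$, so $z_n$ is isogenous to $x_n$.

Let $F$ be the pullback of the Fourier--Jacobi expansion of $f$ \cite[Ch.~V]{FC}, after trivializing the Hodge bundle. For $r=0$ the tuple $y$ is empty, and for $r=1$ it is $p^\lambda$. For $r=2$, reduction theory allows us to write $\lambda=\lambda_1X^2+\lambda_2Y^2+\lambda_3(X-Y)^2$ with $\lambda_1,\lambda_2>0$ and $\lambda_3\ge0$. We take the $p^{\lambda_i}$ with $\lambda_i>0$. The expansion is a power series in these because its indices are positive semidefinite. Finally $F(y,\cdot)\ne0$ because $f$ vanishes on no nonempty open set.
\end{proof}

\subsection{The choice of $x_0$}
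Let $V^\mu\subset V^0\subset V$ be the multiplicative and connected parts of a rational Tate module. Let $\fp$ be the Lie algebra of symplectic similitudes preserving this filtration and acting as zero on $V/V^0$. In the case of $p$-rank one, an element $e\in T(E)$ gives by Cartier duality a homomorphism $E\to\Gh$. We write its logarithm as $\omega(e)\log_E$, and extend $\omega$ linearly.

\begin{prop}\label{p.point}
There are a field $L$ and a point $x_0\in U$, fixed by the group $\cG$ of continuous automorphisms of $C$ over $L(p^\Q)$, with the following properties.
\begin{enumerate}[(a)]
\item The image of $\cG$ acting on $V_{x_0}$ has Lie algebra $\fp$.
\item If $x_1$ has coordinates in $\overline\Q$ and $(x_0-x_1)/p^M$ lies in $\fm_C^3$, then this tuple is independent.
\item In the case of $p$-rank one, $\omega(e)\log_EP(x_0)$ is independent for every nonzero $e\in T(E)\otimes\Q_p$ for which it lies in $\fm_C$.
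\end{enumerate}
\end{prop}
\begin{proof}
We first find a point satisfying (a) over a finite extension $L_1$ of $\Q_p$, with $L=L_1K$.

In the ordinary case, enlarge $L_1$ and choose the point so that $p,q_1,q_2,q_3$ are $\Z_p$-independent in the $p$-adic completion of $L_1^\times$. By Kummer theory, the Galois group of their $p$-power roots is open in $\Z_p(1)^4\rtimes\Z_p^\times$. The Lie algebra of wild inertia contains the derived algebra and surjects onto the cyclotomic quotient, so it is everything. Passing to the stabilizer of the roots of $p$ gives (a).

In the case of $p$-rank one, choose $E$ without formal complex multiplication and $P$ of infinite order. The Galois image on $T(E)$ is open in $\mathrm{GL}_2(\Z_p)$ \cite{Se}. By Kummer theory and irreducibility, the division points of $P$ contribute an open subgroup of $T(E)$. Commutators then give the center of the Heisenberg radical of $\fp$. The subgroup of $\cG$ fixing $\mu_{p^\infty}$ is normal in the Galois group of $L_1$ with solvable quotient, so its Lie algebra contains the perfect algebra $[\fp,\fp]$. The cyclotomic character has open image on $\cG$, whence (a).

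The Frattini subgroup of a compact $p$-adic Lie group is open. So, by Krasner's lemma, (a) persists for all sufficiently close points fixed by $\cG$. Now perturb the three coordinates in turn by Lemma~\ref{l.generic}. Each time take for $\Sigma$ the maximal ideal of a countable field containing $\overline\Q$, the $s_i$ and the earlier coordinates. Once $u$ is chosen, include also the values of $\omega$ on a basis of $T(E)$. Then (b) follows by removing the variables one at a time. For (c), expand the given element around algebraic approximations of $u$, $P$ and these values of $\omega$. It becomes an integral power series which is not constant in $P$, and the lemma applies.
\end{proof}

\section{The ordinary case}\label{s.ord}

In this section and the next, $x_0$ is as in Proposition~\ref{p.point}, $x_n\to x_0$, and $z_n$ is isogenous to $x_n$.

Call a tuple $w$ in $\fm^*$ \emph{analytic} if $w=\Phi(c,(x-x_1)/p^M)$, where $x_1,M$ are as in Proposition~\ref{p.point}(b), $c$ is a tuple in $p\Z_p^*$, and $\Phi$ is a tuple of power series over some $\cO_L$ which is submersive in $x$ for almost all $n$. By Lemma~\ref{l.const} and Proposition~\ref{p.step} with $j=0$, an analytic tuple is $\{0\}$-controlled, and $F(y,w)\neq0$ whenever $F(y,\cdot)\ne0$. Repeated use of Proposition~\ref{p.step} now gives the following.

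\begin{lem}\label{l.blocks}
Suppose that the coordinates of a tuple $w$ are divided into an analytic block and blocks $t^{(1)},\dots,t^{(m)}$, where $\ell_{j_i}(t^{(i)})$ is an independent tuple in $C^\flat$ for pairwise inequivalent scales $j_i\ne0$. If $F(y,\cdot)\ne0$, then $F(y,w)\ne0$.\qed
\end{lem}

\begin{prop}\label{p.ord}
If $\bX$ is ordinary and $F(y,\cdot)\ne0$, then $F(y,z)\ne0$.
\end{prop}
\begin{proof}
Let $\varepsilon$ generate $T(\Gh)$, and lift the coordinates $q_i(x_n)$ to convergent sequences in $\Gt$. Together with $\varepsilon$ they define linear maps $\eta_n\colon\Q_p^4\to\Gt$. The limit $\eta$ is injective by Proposition~\ref{p.point}(a). Serre--Tate coordinates are functorial under isogenies \cite{KatzST}. So for each character $\chi$ of $\cD=\Gh^3$ we have $\chi(z)=\theta\eta_n(v_\chi)$, where $v_\chi\in(\Q_p^4)^*$ is linear in $\chi$. For each $n$ the map $\chi\mapsto v_\chi$ is injective modulo the line of $\varepsilon$.

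Filter the character group by the saturated submodules on which $p^jv_\chi$ is bounded, for varying scales $j$, and choose an adapted basis. On a graded piece with $j\ne0$, the map $\chi\mapsto\lim p^jv_\chi$ is injective. If its image meets the line of $\varepsilon$, arrange that the first basis vector maps into that line. By \eqref{e.torus}, \eqref{e.galois} and Proposition~\ref{p.point}(a), the corresponding coordinates $\chi(z)-1$ have an independent limit at the scale $j$.

On the piece with $j=0$, write $v_\chi=v_\chi^0+c_\chi$ with $v_\chi^0$ constant and $\lim c_\chi=0$. Near $x_0$, the factor $\theta\eta_n(v^0_\chi)$ is a fixed branch of a product of powers of the $q_i$. The other factor is $\exp(\sum_i c_{\chi,i}\log q_i)$. So this block is analytic, and Lemma~\ref{l.blocks} applies.
\end{proof}

\section{The case of $p$-rank one}\label{s.one}

This section is devoted to the following statement.

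\begin{prop}\label{p.one}
If $\bX$ has $p$-rank one and $F(y,\cdot)\ne0$, then $F(y,z)\ne0$.
\end{prop}

\subsection{The Poincar\'e biextension}
The fiber of the biextension at $P$ is an extension $G_P$ of $E$ by $\Gh$. In our trivialization $[p^m](1,Q)=(\mu_m(P,Q),[p^m]Q)$, with $\mu_m\in1+PQ\,W[[u,P,Q]]$. For $\xi\in\widetilde E=\widetilde\bE$ put $\Theta(P,\xi)=\lim_m\mu_m(P,\xi_m)$. Then
\begin{equation}\label{e.theta}
\Theta(P,\xi)\equiv1\bmod P,\qquad\Theta(P,\xi)=\mu_m(P,\xi_m)\,\Theta(P,p^{-m}\xi)^{p^m}.
\end{equation}
This function describes the splitting of $\widetilde G_P$ induced by the splitting of $G_P$ modulo $P$. It is therefore additive for both laws of the biextension. Consequently
\begin{equation}\label{e.pairing}
\Theta(\theta\xi,\xi')/\Theta(\theta\xi',\xi)=\theta\langle\xi,\xi'\rangle
\end{equation}
for a $\Q_p$-bilinear pairing $\widetilde\bE\times\widetilde\bE\to\Gt$. The pairing can be computed modulo $p^\epsilon$, so it depends only on $\bE$. For $e\in T(E)$, the function $\Theta(\cdot,e)$ is the homomorphism given by Cartier duality, with a suitable sign convention. In particular the pairing restricts to the Weil pairing on $T(E)$. These formulas also hold over $\cO_{C^\flat}$, where $\theta$ is the identity on $\Gt$.

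The Tate module of the point $(u,P,q)$ lies in $\widetilde\bX=\Q_p\times\widetilde\bE\times\Gt$. Its elements $(1,\xi,\eta)$ and $(0,e,\eta')$ are characterized by
\begin{equation}\label{e.tate}
\theta\xi=P,\quad\Theta(P,\xi)\,\theta\eta=q,\qquad\text{and}\qquad\theta e=0,\quad\Theta(P,e)\,\theta\eta'=1 .
\end{equation}
For $c\in\Z_p$, the rule $(\xi,\eta)\mapsto(c\xi,c^2\eta)$ defines an endomorphism $[c]$ of $\cD$. The map $[p^m]$ is finite flat and sends a point to an isogenous one. Replacing $F$ by its norm, we may therefore replace $z$ by $[p^m]z$ for any integer $m\ge0$.

The Weierstrass sigma function gives a splitting $\sigma_0(P,Q)$ of the formal biextension over $W[[u]][1/p]$, convergent near the origin. Put
\[P^+=\log_EP,\qquad q^+=\log\bigl(q/\sigma_0(P,P)\bigr).\]
The map $[c]$ multiplies these by $c$ and $c^2$, which extends them to the whole disc. For large $M$, the tuples $(u,P^+/p^M,q^+/p^M)$ and $(u,P/p^M,(q-1)/p^M)$ are integral power series in each other.

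Let $\cO_\cE$ be the $p$-adic completion of $W((u))$, with fraction field $\cE$ and residue field $\kappa=k((u))$. Over $\cO_\cE$ the universal elliptic curve is ordinary. So the formal biextension has a unique splitting $\sigma(P,Q)$ \cite{MT}, and there is an isomorphism $\psi\colon E\to\Gh$ over the completed maximal unramified extension. We have
\[\sigma(P,Q)=\sigma_0(P,Q)\exp(b\,P^+Q^+),\qquad b\in\cE .\]
By Coleman \cite{Col}, the splitting $\sigma$ corresponds to the unit root splitting of the Hodge filtration. Thus $b$ is the value at the unit root line of an affine coordinate on the space of lines in $H^1_{\mathrm{dR}}$ other than the Hodge line.

\subsection{Two transcendence lemmas}

\begin{lem}\label{l.sigma}
Let $0\ne G\in k^*[[u,P,q-1]]$ and let $\chi_1\ne1$ and $\chi_2$ be characters of a formal torus. Put $\mathsf P=\psi^{-1}(\chi_1)$ and $\mathsf Q=\sigma(\mathsf P,\mathsf P)\chi_2$, reduced modulo $p$. Then $G(u,\mathsf P,\mathsf Q)\ne0$ as a power series over $k^*((u))^{\mathrm{sep}}$.
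\end{lem}
\begin{proof}
Suppose that it vanishes. We may assume that the torus has dimension one. By Igusa's theorem \cite[Thm.~4.3]{Katz}, the Galois group of $k^*((u))$ acts on $\psi$ through infinitely many elements $a\in\Z_p^\times$. Conjugating, and then raising the variable to the power $a$, gives $G(u,\mathsf P,\sigma(\mathsf P,\mathsf P)\chi_2^a)=0$. By Weierstrass preparation this forces $\chi_2=1$. So $G(u,P,\sigma(P,P))=0$.

Work over the completed algebraic closure of $k^*((u))$. The series $\sigma(P,P)$ is algebraic over the ring of convergent power series, hence convergent. The quotient of $\sigma(P+Q,P+Q)$ by $\sigma(P,P)\sigma(Q,Q)\sigma(P,Q)^2$ is a unit of $k[[u,P,Q]]$. So $\sigma^2$ converges when $\val(P),\val(Q)\ge\rho$, for some $\rho$. Since $\sigma$ is a splitting,
\[\sigma(P,[p^m]Q)^2=\mu_m(P,Q)^2\sigma(P,Q)^{2p^m}\equiv\mu_m(P,Q)^2\pmod{P^{p^m}}.\]
Let $e=(e_i)$ generate $T(E)\simeq\Z_p$. By the Newton polygon of $[p]$, this map sends the disc $\Delta_i=\{\val(Q)\ge\val(e_i)\}$ into $\Delta_{i-1}$ for $i\ge2$. Choose $N$ such that $[p^{N+1}]\Delta_1$ lies in $\{\val(Q)\ge\rho\}$. For $m=i+N$ the congruence is then an identity of analytic functions on $\Delta_i$. At $Q=e_i$ it gives $\Theta(P,e)^{2p^N}\equiv1$ modulo $P^{p^m}$, by \eqref{e.theta}. As $i$ is arbitrary, the nonzero homomorphism $\Theta(\cdot,e)$ has finite order, which is absurd.
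\end{proof}

The next lemma is a local form of the transcendence of $E_2$ over overconvergent modular forms \cite{CGJ}.

\begin{lem}\label{l.E2}
Let $G_0,\dots,G_d\in\cO_\Omega[[u]]$, where $G_d$ has finitely many zeros in the open unit disc. Then $\sum G_ib^i\ne0$ in the completion of $\cO_\Omega[[u]][1/pu]$ for the Gauss norm.
\end{lem}
\begin{proof}
The unit root line is horizontal, so $b$ satisfies the Riccati equation of the Gauss--Manin connection. If $\sum G_ib^i=0$, then every conjugate of $b$ over $\operatorname{Frac}\cO_\Omega[[u]]$ satisfies both equations. Take a conjugate $b'$ in an algebraic closure of the field of meromorphic functions on the disc. The connection is trivial on the disc, so $b'$ is the coordinate of a constant line. It is thus meromorphic, with a pole wherever that line is the Hodge line. The Gross--Hopkins period map is surjective with infinite fibers \cite{GH}, so $b'$ has infinitely many poles. Each is a zero of $G_d$, a contradiction.
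\end{proof}

\subsection{The isogeny}
Write $V_z=\gamma V_x$ with $\gamma=(\alpha,\delta,\beta)$ and $\alpha\beta=\Nrd\delta$. After scaling $\gamma$, the sequence $\delta$ lies in a compact set. Changing $x_n$ by automorphisms of $\cD$ which tend to the identity, we make $\delta$ constant. Choose convergent bases of the Tate modules to identify $V_{x_n}$, with its filtration, with $V=V_{x_0}$. The inclusions into $\widetilde\bX$ become maps $(\pr,\xi_n,\eta_n)$ converging to a $\cG$-equivariant map $(\pr,\xi,\eta)$. We write $\bar v$ for the class of $v$ modulo $V^\mu$.

From now on $u,P,q,E$ refer to $z$. By \eqref{e.tate}, every lift $\xi_z$ of $P$ comes from some $v\in V^*$ with
\begin{equation}\label{e.z}
\xi_z=\delta\xi_n(v),\quad q=\Theta(P,\xi_z)\,\zeta,\quad\zeta=\theta\eta_n(\beta v),\quad\beta=\Nrd(\delta)\pr(v).
\end{equation}

\begin{lem}\label{l.lie}
Let $v,v'\in V$ be nonzero, let $D\subset V^0/V^\mu$ be a line, and let $\fp_D\subset\fp$ be its stabilizer.
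\begin{enumerate}[(a)]
\item We have $\fp_Dv\ne0$. If $v'\notin\Q_pv$, the annihilator of $v$ in $\fp$ does not kill $v'$.
\item If $\bar v\notin D$, then $\fp_D\bar v=V^0/V^\mu$, and the annihilator of $\bar v$ in $\fp_D$ kills no nonzero element of $\Q_pv+V^\mu$.
\item The map $\eta$ is injective and $\ker\xi=V^\mu$. If $\bar v\notin D$, then $\langle\xi(v),\xi(D)\rangle\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a basis $f_0,\dots,f_3$ adapted to the filtration. An element of $\fp$ is a triple $(A,h,c)$ with $A\in\mathfrak{gl}_2$, $h\in\langle f_1,f_2\rangle$ and $c\in\Q_p$. It acts by
\[f_0\mapsto\operatorname{tr}(A)f_0,\qquad f_i\mapsto Af_i+\det(h,f_i)f_0\ \ (i=1,2),\qquad f_3\mapsto h+cf_0 .\]
After conjugating and scaling, $D=\Q_pf_1$ and $v$ is a basis vector. Then (a) and (b) follow by inspection. The only nonzero proper $\fp$-stable subspaces are $V^\mu$ and $V^0$. Since $\eta$ is nonzero on $V^\mu$ and $\xi$ is nonzero on $V^0$, this determines the kernels. If the pairing in (c) vanished, then by (b) so would the Weil pairing of $V^0/V^\mu$ with $D$.
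\end{proof}

Let $T'\subset V^0/V^\mu$ be the Tate module of the elliptic part of $x$. We can write
\[T(E)=\delta\xi_n\bigl(p^{-a}\Z_pe_1+p^{a'}T'\bigr),\]
where $e_1$ is primitive, $a+a'\ge0$ and $a'-a$ is finite. Let $D$ be the line spanned by $\lim e_1$.

\begin{lem}\label{l.u}
The exponent $a$ is finite if and only if $j(u)=0$. If $j=j(u)\ne0$, then $j-2a$ is finite and $T(\ell_jE)$ spans $\delta\xi(D)$. Moreover $\ell_j(u)$ lies in $C^\flat$, and its stabilizer in $\cG$ is that of $D$.
\end{lem}
\begin{proof}
By Lemma~\ref{l.cont}, the limit of $p^{j/2}T(E)$ is $T(\ell_jE)$. This has rank two if $j=0$ and rank one otherwise, which gives the first assertions.

Let $a$ be infinite. For $m\equiv a\bmod2$, let $u_m$ be the parameter of the deformation whose lattice is obtained by replacing $(a,a')$ with $(m,m+a'-a)$. For infinite $m$, its canonical subgroup of order $p^4$ is the part of its $p^4$-torsion killed by $\ell_{j(u_m)}$. Dividing by it gives the deformation with parameter $u_{m-2}$. Hence $u_m^{p^4}\equiv u_{m-2}\bmod p^{1/2}$ \cite[Ch.~3]{Katz}. As this holds for all infinite $m\le a$, it holds for all $m\le a$ beyond a finite bound. For finite $m$, the element $\lim u_m$ lies in $C$ and depends only on $x_0$ and $D$, equivariantly. Up to a fixed power of Frobenius, $\ell_j(u)$ is the limit in $C^\flat$ of $((\lim u_m)^\flat)^{p^{2m}}$. So it is fixed by the stabilizer of $D$. Conversely it determines $T(\ell_jE)$, hence $D$.
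\end{proof}

\subsection{Proof of Proposition~\ref{p.one}}\label{s.cases}
We make two preliminary remarks. If $j(u)=0$, then $u$ is a fixed branch of a Hecke correspondence evaluated at $x$, so it is analytic. Next, suppose that $j'=j(q-1)\gg j(P)$. Then \eqref{e.theta}, \eqref{e.z} and \eqref{e.torus} give $\ell_{j'}(q)=\eta(v')$ with $v'\ne0$. By Lemmas~\ref{l.lie}(a) and~\ref{l.u}, the limit of $q-1$ is independent, and so is the limit of $(u,q-1)$ if $j(u)\sim j'$.

\medskip
\noindent\emph{Case 1: $j(u)=j(P)=0$.}
Let $v_0\in V$ be a fixed lift of the \'etale generator. Let $z'$ be the point with elliptic part $E$ whose Tate module contains $(1,\delta\xi_n(v_0),\Nrd(\delta)\eta_n(v_0))$. It is the image of $x$ under a fixed local analytic isomorphism defined over some $L$. By \eqref{e.tate}, for each $n$ we have $[p^m]z=[p^m\pr(v)]z'$ for large $m$. Hence
\[P^+(z)=\pr(v)P^+(z'),\qquad q^+(z)=\pr(v)^2q^+(z').\]
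As $P(x_0)$ has infinite order, $\pr(v)$ is bounded. After replacing $z$ by $[p^m]z$, the valuation of $P$ is as large as we like, and so is that of $q-1$ if $j(q-1)=0$. Thus either $(u,P,q-1)$ is analytic, or $(u,P)$ is analytic and $q-1$ is a block of its own. Lemma~\ref{l.blocks} applies.

\medskip
\noindent\emph{Case 2: $j=j(P)\ne0$ and $j(u)\lesssim j$.}
By Lemma~\ref{l.cont}, the limit $\xi'=\lim p^{j/2}\xi_z$ exists and equals $\delta\xi(v')$ with $\bar v'\ne0$. On the group $\ell_jE$, which is defined over $\cO_{C^\flat}$, we have
\[P':=\ell_jP=\theta\xi',\qquad\Theta':=\ell_j\Theta(P,\xi_z)=\Theta(P',\xi').\]
The second formula uses \eqref{e.theta}. If $j(u)\sim j$ and $\bar v'\in D$, then $P'$ is torsion, and replacing $z$ by $[p^m]z$ leads to Case~3. We exclude this. Put $D'=D$ if $j(u)\sim j$, and otherwise let $D'$ be any line in $V^0/V^\mu$ not containing $\bar v'$. The stabilizer $\cG'$ of $D'$ fixes $\ell_ju$. By Lemma~\ref{l.lie}(b), its orbit on $\bar v'$ is open in $\bar v'+V^0/V^\mu$. So its orbit on $P'$ is infinite.

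If $j(q-1)\gg j$, Lemma~\ref{l.blocks} already applies. Otherwise $\ell_jq=\Theta'\eta(v'')$ with $v''\in\Q_pv'+V^\mu$. We must show that $(P',\ell_jq-1)$ is independent, together with $\ell_ju$ if $j(u)\sim j$. If $v''\ne0$, this follows from \eqref{e.galois} and Lemma~\ref{l.lie}(b), since the stabilizer of $\bar v'$ in $\cG'$ fixes $\Theta'$. Assume that $v''=0$. Choose a small nonzero $e\in\delta\xi(D')$, so that $\langle\xi',e\rangle\ne1$ in $1+\fm_{C^\flat}$. For large $N$, the element $\xi'+p^Ne$ is conjugate to $\xi'$ under $\cG'$. Let $(P_N,\Theta_N)$ be the corresponding conjugate of $(P',\Theta')$.

If $j(u)\sim j$, then $e\in T(\ell_jE)$. So $P_N=P'$ and $\Theta_N=\Theta'\langle\xi',e\rangle^{p^N}$, and \eqref{e.galois} applies.

If $j(u)\ll j$, then $\ell_jE=\bE$, and $P_N-P'$ has valuation $p^{2N}\val(e)$. By additivity of $\Theta$, \eqref{e.theta} and \eqref{e.pairing},
\[\Theta_N\equiv\Theta'\cdot\Theta(P',p^Ne)\equiv\Theta'\langle\xi',e\rangle^{p^N}\pmod{P_N-P'}.\]
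So $\val(\Theta_N-\Theta')$ is a constant times $p^N$ for large $N$. Suppose that a nonzero $\cG$-invariant series vanishes at $(P',\Theta')$, hence at every $(P_N,\Theta_N)$. Divide it by the largest possible power of $T_1-P'$, and let $d$ be the order of vanishing at $\Theta'$ of its restriction to $T_1=P'$. We get $d\val(\Theta_N-\Theta')\ge\val(P_N-P')-O(1)$, which fails for large $N$. So Lemma~\ref{l.blocks} applies here too.

\medskip
\noindent\emph{Case 3: $j=j(P)\ll j(u)$.}
The map $\ell_j$ extends from $W[[u]]$ to $\cO_\cE$, and $\ell_jE$ is the formal group of an ordinary elliptic curve. By Lemma~\ref{l.cont} at the scale $j(u)$, we can modify $\xi_z$ by an element of $T(E)$ so that $\lim p^a\xi_z=0$. The components of $\xi_z$ then have scale $\ll j(u)$. The map $[p]$ preserves such scales, so all components have scale $j$. The splitting $\sigma$ satisfies the same recursion \eqref{e.theta} as $\Theta$. Also $e=p^{-a}\delta\xi_n(e_1)$ specializes to a generator of the \'etale Tate module of the ordinary curve. Hence, for a suitable choice of $\psi$,
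\begin{equation}\label{e.ST}
\ell_j\Theta(P,\xi_z)=\sigma(\ell_jP,\ell_jP),\qquad\ell_j\Theta(P,e)=\psi(\ell_jP).
\end{equation}

If $j\ne0$, then \eqref{e.tate} and \eqref{e.torus} give $\psi(\ell_jP)=\eta(v_1)$ with $v_1\ne0$. We put $t_1=P$ and $\tau=\eta(v_1)-1$.

If $j=0$, fix a large $M$. After replacing $z$ by $[p^m]z$ we can write $P=[c]P_0$, where $\val(P_0)>2M+1$ is finite, and $c$ is $1$ or an infinite power of $p$. Choose a lift $\xi_0$ of $P_0$ with $\lim p^a\xi_0=0$, and take $\xi_z=c\xi_0$. Then \eqref{e.ST} holds for $(P_0,\xi_0)$. By \eqref{e.pairing},
\begin{equation}\label{e.log}
\log\Theta(P_0,e)=\Nrd(\delta)\,p^{-a}c^{-1}\pr(v)\,\omega(e_1)\,P^+(x),
\end{equation}
where $\omega$ refers to $x$. The left side has a nonzero limit, which we write as $p^{2M}\tau$. Then $\tau\in\fm_C$ is independent by Proposition~\ref{p.point}(c). We put $t_1=P_0^+/p^M$, so that $\ell_0t_1=p^M\tau/\psi'(0)$.

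In both situations $\tau$ is independent, and $\ell_jt_1$ is a nonconstant integral power series in $\tau$. Its coefficients lie in the field $\cK$ of Lemma~\ref{l.field} for any tuple $w$ containing $u$. The parameter $c$ is omitted below when $j\ne0$ or $c=1$.

\smallskip
\noindent\emph{Case 3a: $j(q-1)\gg j$.}
Regard $F$ as an admissible series in $(y,c,u,q-1,t_1)$. By the preliminary remarks and Proposition~\ref{p.step}, the tuple $w=(c,u,q-1)$ is controlled by scales $\gg j$, and $F(y,w,\cdot)\ne0$. Apply \eqref{e.limit} and substitute the series for $\ell_jt_1$. Lemma~\ref{l.field} gives $F(y,z)\ne0$.

\smallskip
\noindent\emph{Case 3b: $j(q-1)\lesssim j\ne0$.}
Now $\ell_j\zeta=\eta(v_2)$. Choose a basis of $\Z_pv_1+\Z_pv_2$. Its image under $\eta-1$ is an independent tuple $\tau'$, by Lemma~\ref{l.lie}(a). By \eqref{e.ST} we have $(\ell_jP,\ell_jq)=(\mathsf P(\tau'),\mathsf Q(\tau'))$, with $\mathsf P,\mathsf Q$ as in Lemma~\ref{l.sigma}.

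Let $g$ be a content of $F(y,\cdot)$ and let $G\in k^*[[u,P,q-1]]$ be the reduction of $F/g$ modulo $\fm^*$. Write $F_\nu(y,u)$ for the coefficients of $F$ in $(P,q-1)$. By Lemma~\ref{l.field}, it suffices to show that
\[H=\sum_\nu\ell_j\bigl(F_\nu(y,u)/g\bigr)\,(\mathsf P,\mathsf Q-1)^\nu\]
is a nonzero series. By Lemma~\ref{l.sigma}, some coefficient of $G(u,\mathsf P,\mathsf Q)$ is nonzero. It is a finite sum $\sum G_\nu b_\nu$, with the $b_\nu$ in a finite separable extension $\kappa'/\kappa$ of degree $d$. This extension is totally ramified, so $\kappa'\otimes_\kappa k^*((u))$ is a field and the sum has nonzero norm. Lift the norm form of $\sum X_\nu b_\nu$ to a form $N$ over $W[[u]][1/u]$. For large $m$, the admissible series $u^mN(F_\nu)$ has content of the same valuation as $g^d$. By Proposition~\ref{p.step} for the variable $u$, the element $\ell_j(N(F_\nu(y,u)/g))$ is a unit. So the coefficient $\sum\ell_j(F_\nu(y,u)/g)b_\nu$ of $H$ is nonzero.

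\smallskip
\noindent\emph{Case 3c: $j(q-1)=j=0$.}
We may assume that $\val(q-1)>M$. By \eqref{e.log}, the elements $\pr(v)$ and $\beta$ have the size of $cp^a$, up to a bounded factor. Since $\lim p^a\xi_0=0$, we have $\lim p^ac^{-1}\bar v=0$. The linear map $\log\theta\eta_n$ kills $V^\mu$, so \eqref{e.z} gives $\lim c^{-2}\log\zeta=0$. By biadditivity,
\[q^+=c^2\log\bigl(\Theta(P_0,\xi_0)/\sigma_0(P_0,P_0)\bigr)+\log\zeta .\]
Thus $t_2=c^{-2}q^+/p^{2M}$ satisfies $\ell_0t_2=b\,(\ell_0t_1)^2$, by \eqref{e.ST}.

Regard $F$ as an admissible series in $(y,c,u,t_1,t_2)$. Write $F=\sum s_iF_i$ as in Lemma~\ref{l.field}, and let $g$ be a content of least valuation among those of the $F_i(y,c,\cdot)$. By that lemma, it suffices to show that the limit of some $F_i/g$ remains nonzero after the substitution $T_2=bT_1^2$.

The coefficient of $T_1^m$ is the value of a finite sum $\sum_lG_lb^l$, where $gG_l$ is the coefficient of $T_1^{m-2l}T_2^l$ in $F_i$. Choose $i$ and $m$ so that some $G_l$, as a series in $u$, has a unit coefficient. Apply $\ell_0$ to the coefficients to get $\bar G_l\in\cO_\Omega[[u]]$. Each nonzero $\bar G_l$ has a coefficient of maximal absolute value, by Lemma~\ref{l.finite}, and hence finitely many zeros. By Lemma~\ref{l.E2}, the sum $\sum\bar G_lb^l$ has nonzero Gauss norm. If $b$ is replaced by an approximation in $W[[u]][1/pu]$, Proposition~\ref{p.step} shows that the value in $\Omega$ has absolute value equal to the Gauss norm. The same then holds for $b$ itself. So the coefficient is nonzero, and the proof is complete.\qed

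\section{The supersingular case}\label{s.ss}

Here we use a different generic point and count ranks of value groups.

\begin{prop}\label{p.ss}
The closure of $\HO(Z)$ has no interior point with supersingular reduction.
\end{prop}

Suppose that it has one. On its residue disc, identify the special fiber up to isogeny with $\bE^2$, in such a way that both factors are isotropic. Let $J$ be the group of self-quasi-isogenies of $\bE^2$ respecting the polarization up to a scalar. Choose $x_n\in\HO(Z)$ in this disc whose three coordinates, centered at the interior point, have valuations tending to real numbers which are linearly independent in $\mathbb R/\Q$. Put $x'=\ell_0(x)$, and let $V$ be its rational Tate module.

The \emph{rank} of a complete algebraically closed subfield is the $\Q$-dimension of its value group if it lies in $\Omega^\flat$, and of its value group modulo $\Q$ if it lies between $C$ and $\Omega$. Adjoining one element raises the rank by at most one. A field over which $x'$ is defined has rank at least three.

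We recall from \cite[\S\S3.2, 5.1]{SW} the quasi-logarithm $\qlog$, from the universal cover of $\bE^2$ to its Dieudonn\'e module tensored with $\Omega$. It is injective because the slopes are less than one. The image of $V$ spans the Hodge filtration, and the kernel of $\qlog$ on $V\otimes\Omega$ is the Hodge--Tate filtration $\Lambda$. The period map is \'etale, so $x'$ is defined over any complete algebraically closed extension of $C$ over which its Hodge filtration is defined.

\begin{lem}\label{l.rank}
\begin{enumerate}[(a)]
\item A field of definition of $\Lambda$ has rank at least three. In particular $\Lambda$ is transverse to every Lagrangian of $V$.
\item A subfield of $\Omega^\flat$ containing the coordinates of a nonzero element of $V$ has rank at least two. If it contains those of a basis of a Lagrangian, it has rank at least three.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By \cite[Thm.~B, Thm.~5.1.4]{SW}, the $p$-divisible group descends to such a field, and is there isogenous to $\bE^2$ modulo $p$. All self-quasi-isogenies of $\bE^2$ over $\cO_\Omega/p$ are constant \cite[Thm.~A]{SW}. So $V$, and with it the Hodge filtration, is defined over the field.

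(b) Let the subfield have rank $r$. Adjoin $\varpi$ and untilt. This gives a subfield of $\Omega$ containing $C$, of rank at most $r$, over which the quasi-logarithms are defined. The Lagrangians containing a given nonzero vector form a projective line, so $3\le r+1$. By (a), the quasi-logarithms of a basis of a Lagrangian span the Hodge filtration, and then $3\le r$.
\end{proof}

\begin{lem}\label{l.iso}
Let $G$ be a principally polarized $p$-divisible group over $\cO_{\Omega_j}$, isogenous to $\bE^2$ modulo a pseudo-uniformizer, compatibly with the polarizations up to a scalar. If $T(G)\ne0$, then $T(G)\not\subset\widetilde\bE\times0$.
\end{lem}
\begin{proof}
The universal cover is the space of sections of $\cO(1/2)^2$ on the Fargues--Fontaine curve. In characteristic zero, $T(G)$ generates this bundle generically \cite[\S5.1]{SW}. In characteristic $p$ we use de Jong's reverse slope filtration; see \cite[\S5.4]{Ked}. It gives a self-dual filtration by subbundles whose graded pieces are the semistable bundles attached to the isoclinic parts of the generic fiber, and whose first step is $T(G)\otimes\cO$. Suppose that this step lies in the isotropic factor $\cO(1/2)$. It cannot have rank two, since $\cO^2\not\simeq\cO(1/2)$. If it has rank one, then $\cO(1/2)/\cO\simeq\cO(1)$ embeds in the middle graded piece, which is semistable of slope $1/2$. This is impossible.
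\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.ss}]
Choose $z_n\in Z$ of which $x_n$ is a Hecke translate. The compositum of $C$ and $K^*$ in $C^*$ has value group $\Q+\Z^*$. Let $\mathcal F\subset C^*$ be the algebraic closure of the field generated by $z$ over this compositum. Let $r_j$ be the rank of the closure of the image of $\mathcal F$ under $\ell_j$. Since $\dim Z\le2$, Abhyankar's inequality gives
\begin{equation}\label{e.abh}
\textstyle\sum_jr_j\le2,
\end{equation}
where the sum is over any set of inequivalent scales.

Let $j$ be the scale of a generator of the ideal spanned by $p$ and the equations of the supersingular locus at $z$. That locus is covered by finitely many Moret-Bailly lines, over which the $p$-divisible group is isogenous to $\bE^2$ \cite{KO}. Lifting $z$ to one of them, we get an isogeny of bounded degree from the $p$-divisible group $G$ of $z$ to $\bE^2$, modulo an element of scale $j$. It is defined over the valuation ring of $\mathcal F$ and respects the polarizations up to a scalar. By Lemma~\ref{l.cont},
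\[T(\ell_jG)=\lim p^{j/2}T(G),\]
and this module is defined over the field of rank $r_j$. It has rank four if $j=0$. If $j\ne0$, the generic fiber of $\ell_j(z)$ is not supersingular, so it has rank one or two.

Use the Cartan decompositions of $\mathrm{GSp}_4(\Q_p)$ and of $J$. Up to bounded index,
\[T(G)=\gamma\,\langle p^{-a_1}e_1,\ p^{-a_2}e_2,\ p^{a_2}e_2^\vee,\ p^{a_1}e_1^\vee\rangle,\qquad\gamma=\gamma_1\operatorname{diag}(p^{-b},p^b)\gamma_2 .\]
Here $(e_i,e_i^\vee)$ is a symplectic basis of the Tate module of $x$, the $\gamma_i$ lie in a compact subset of $J$, $a_1\ge a_2\ge0$ and $b\ge0$. By Lemma~\ref{l.rank}(b), the first coordinate is injective on $(\lim\gamma_2)V$. So if $b$ were infinite, $T(\ell_jG)$ would lie in $(\lim\gamma_1)(\widetilde\bE\times0)$, against Lemma~\ref{l.iso}. Thus $\gamma$ has a limit in $J$. Up to this limit, $T(\ell_jG)\otimes\Q_p$ is spanned by the limits of those basis vectors whose exponent differs from $-a_1$ by a finite amount.

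If $j=0$, we obtain all of $V$, so $r_0\ge3$. If $j\ne0$ and $a_1-a_2$ is finite, we obtain a Lagrangian, so $r_j\ge3$ by Lemma~\ref{l.rank}(b). Both contradict \eqref{e.abh}.

In the remaining case $a_1-a_2$ is infinite, $r_j\ge2$, and the generic fiber of $\ell_j(z)$ has $p$-rank one. By Lemma~\ref{l.rank}(a), the Hodge--Tate filtration of $x$ is spanned by vectors $e_l^\vee+\sum_iw_{il}e_i$, with $(w_{il})$ symmetric and bounded. The limits of the three entries generate a field of rank three over $C$. In the rescaled basis, the Hodge--Tate filtration of $\ell_0(z)$ has matrix $(\lim p^{a_i+a_l}w_{il})$.

If $a_2$ is finite, the entry with $i=l=2$ shows that $r_0\ge1$. If $a_2$ is infinite, the filtration is rational, so $\ell_0(z)$ has ordinary reduction \cite[Thm.~B]{SW}. A lift of the Hasse invariant then has a nonzero scale $j'$ at $z$. We have $j'\ll j$ because the Hasse invariant vanishes at $\ell_j(z)$, and $r_{j'}\ge1$. Either way \eqref{e.abh} fails.
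\end{proof}

\section{Proofs of the main results}\label{s.end}

\begin{proof}[Proof of Theorem~\ref{A}]
The map $\mathrm{Sh}(C)\to\cA_2(C)$ is continuous and open, and it sends $\HO(Z)$ into the Hecke orbit of the image of $Z$. So we may work on $\cA_2$. Suppose that the closure of $\HO(Z)$ has an interior point. By Proposition~\ref{p.ss}, the group $\bX$ attached to it is ordinary or has $p$-rank one. Take $U$ from Proposition~\ref{p.eq} and $x_0\in U$ from Proposition~\ref{p.point}. The resulting equation $F(y,z)=0$ contradicts Proposition~\ref{p.ord} or Proposition~\ref{p.one}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
After stratifying the base and passing to finite covers, the family is isogenous to a principally polarized one. So every fiber is isogenous to a point of a fixed subvariety $Z\subset\cA_2$ of dimension at most two. A point isogenous to a point of $Z$ lies in $\HO(Z)$ unless it has an endomorphism outside $\Z$. It remains to see that such points are nowhere dense. For good reduction this is due to Maulik and Poonen \cite{MP}. The following argument covers all reduction types.

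If the claim fails, Lemma~\ref{l.generic} gives a point $x_0$ of some disc $\cD$ which satisfies Proposition~\ref{p.point}(b) and is a limit of points $x_n$ with extra endomorphisms. These induce nonzero elements of trace zero in $\operatorname{End}(\bX)\otimes\Q$ preserving the Hodge filtrations at $x_n$. Rescale them and pass to a limit. We get a nonzero element of trace zero preserving the Hodge filtration at $x_0$. The period map to the Lagrangian Grassmannian is \'etale and defined over $K$, so this is a nontrivial analytic condition over $K$. It contradicts the choice of $x_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} A.~Bertapelle and N.~Mazzari, \emph{On deformations of $1$-motives}, Canad. Math. Bull. 62 (2019).

\bibitem{BWZ} A.~Bertapelle, S.~Wang and H.~Zhao, \emph{Log $p$-divisible groups and semistable representations}, arXiv preprint, 2023.

\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

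\bibitem{Chai} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008).

\bibitem{Col} R.~Coleman, \emph{The universal vectorial bi-extension and $p$-adic heights}, Invent. Math. 103 (1991).

\bibitem{CGJ} R.~Coleman, F.~Gouv\^ea and N.~Jochnowitz, \emph{$E_2$, $\Theta$, and overconvergence}, Internat. Math. Res. Notices (1995).

\bibitem{DD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fu1} Y.~Fu, \emph{Towards a $p$-adic nowhere density conjecture of Hecke orbits}, arXiv:2506.06932.

\bibitem{Fu2} Y.~Fu, \emph{A rigid analytic curve can have a dense $p$-adic orbit}, arXiv:2610.12759.

\bibitem{Fu3} Y.~Fu, \emph{Hecke orbits on globally Drinfeld-uniformized Shimura varieties are $p$-adically nowhere dense}, arXiv:2610.28869.

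\bibitem{GH} M.~Hopkins and B.~Gross, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).

\bibitem{KO} T.~Katsura and F.~Oort, \emph{Families of supersingular abelian surfaces}, Compositio Math. 62 (1987).

\bibitem{Katz} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.

\bibitem{KatzST} N.~Katz, \emph{Serre--Tate local moduli}, Lecture Notes in Math. 868, Springer, 1981.

\bibitem{Ked} K.~Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).

\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{MT} B.~Mazur and J.~Tate, \emph{Canonical height pairings via biextensions}, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem{Ray} M.~Raynaud, \emph{$1$-motifs et monodromie g\'eom\'etrique}, Ast\'erisque 223 (1994).

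\bibitem{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{SW} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem{Serban} V.~Serban, \emph{An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture}, J. Th\'eor. Nombres Bordeaux 30 (2018).

\bibitem{Se} J.-P.~Serre, \emph{Sur les groupes de Galois attach\'es aux groupes $p$-divisibles}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem{TV} J.~Tate and J.~F.~Voloch, \emph{Linear forms in $p$-adic roots of unity}, Internat. Math. Res. Notices (1996).

\end{thebibliography}
\end{document}
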